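\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newcommand{\sL}{\mathsf L}\newcommand{\sC}{\mathsf C}\newcommand{\sD}{\mathsf D}\newcommand{\cc}{\mathsf c}\newcommand{\sd}{\mathsf d}
\newcommand{\fc}{\mathfrak c}\newcommand{\e}{\varepsilon}\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
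\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Delocalization of L\'evy Band Matrices up to the Mobility Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N\times N$ real symmetric band matrices on a $d$-dimensional torus, with bandwidth $W\ge N^c$ and independent symmetric $\alpha$-stable entries, $0<\alpha\le1$. The entries have no mean, and for $\alpha<1$ even the mean-field model has a localized phase. At every energy where the Poisson weighted infinite tree is delocalized, we prove that all eigenvectors satisfy, with high probability: (1) $\|\psi\|_\infty^2\le N^{\e}(W^{-2}+N^{-1})$ if $d=1$; (2) $\|\psi\|_\infty^2\le N^{-1+\e}$ if $d\ge2$. These energies form an open set containing $0$, which is the whole real line for Cauchy entries. The main difficulty is that the diagonal resolvent entries stay random and the density of states does not identify the phase. We overcome it with a flow that adds the jumps of the entries in decreasing order of size and nearly conserves an order parameter of the transition.
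\end{abstract}
\maketitle

\section{Introduction}

Anderson \cite{And} discovered that disorder can confine the eigenstates of a quantum particle. Random matrix theory offers two standard ways to weaken the mean-field structure of a Wigner matrix until this happens. One can restrict the range of the entries, or one can give them heavy tails.

The first way leads to random band matrices, whose entries connect sites of a $d$-dimensional torus at distance at most of order $W$. In dimension one, numerical work \cite{CMI} and the nonlinear $\sigma$-model \cite{FM} predict a localization length of order $W^2\wedge N$, where $N$ is the number of sites. For $d\ge2$, any polynomial bandwidth is predicted to give complete delocalization.

The second way leads to the L\'evy matrices of Cizeau and Bouchaud \cite{CB}, whose entries are i.i.d.\ and $\alpha$-stable. Their local limit is the Poisson weighted infinite tree (PWIT) \cite{BCC}. According to \cite{TBT}, all bounded energies are delocalized if $\alpha\ge1$, while for $\alpha<1$ a mobility edge separates delocalized small energies from localized large ones.

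L\'evy band matrices combine the two mechanisms. The natural conjecture is that the tree decides \emph{which} energies are delocalized, and that diffusion then decides \emph{how far} the eigenvectors extend, with the same exponents as for Gaussian entries. For Cauchy band matrices the scale $W^2$ was suggested in \cite{Fra}.

\subsection{Overview of the main results}

We prove the delocalization part of this conjecture in the infinite-mean range $0<\alpha\le1$. Throughout the delocalized phase $\cD$ of the tree, the eigenvectors occupy at least $N^{-\e}(W^2\wedge N)$ sites if $d=1$ and at least $N^{1-\e}$ sites if $d\ge2$ (Theorem \ref{thm:deloc}). This follows from a local law (Theorem \ref{thm:local}), whose proof also gives quantum ergodicity (Theorem \ref{thm:qe}). The definition of $\cD$ is purely qualitative, and no stability of a self-consistent equation is assumed. We also show that $\cD$ is open, that $0\in\cD$, and that $\cD=\R$ when $\alpha=1$ (Proposition \ref{prop:phase}). We do not prove a matching upper bound on the localization length, and we do not study local eigenvalue statistics.

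For light-tailed band matrices, Yau and Yin \cite{YY} proved delocalization in $d=1$ when $W\ge N^{1/2+\e}$. Erd\H os and Riabov \cite{ER} allowed general profiles and entry laws under moment assumptions, and Drogin \cite{Dro} proved localization on the scale $W^2$. Higher dimensions were treated in \cite{D2,D3,LY}, and slowly decaying variance profiles in \cite{FYY}. In all these delocalization results the diagonal of the resolvent is asymptotically deterministic.

For mean-field L\'evy matrices, the limiting spectral measure was found in \cite{BAG}, and partial delocalization was proved in \cite{BG13,BG17}. Aggarwal, Lopatto and Yau \cite{ALY} obtained complete delocalization and GOE statistics for $\alpha\in(1,2)$ at nonzero energies, and at small energies for all $\alpha$ outside a countable set. Aggarwal, Bordenave and Lopatto \cite{ABL} established the mobility edge of the tree for $\alpha$ near $0$ or $1$. For heavy-tailed band matrices, the known results concern the global spectrum when $W\asymp N$ \cite{BDG} and the extreme eigenvalues and their eigenvectors \cite{BGP}. We are not aware of a published delocalization result at bounded energy for band matrices with infinite-mean entries and $W^d\ll N$.

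\subsection{New ideas}

The small jumps of the entries serve as a regularizing noise, as the small entries do in \cite{ALY}. We add those inside the diagonal blocks one at a time, from large to small. When the missing jumps have total variance $\tau$, they have size at most $h\asymp\tau^{1/(2-\alpha)}$, and we compensate for them by a shift of order $\tau$ in the spectral parameter. This is a jump version of the characteristic flow of \cite{vSW,DY,YY}. For $\alpha\le1$ we have $h\gtrsim\tau$, so the trivial bound $1/\tau$ on the resolvent does not make a jump perturbative. Information on the phase is therefore indispensable.

\medskip\noindent{\bf From constant scales to a polynomial scale.}
We use the order parameter $\E[\im G_{xx}/|G_{xx}+\ii|^2]$. While it is bounded below, all resolvent entries have stretched exponential tails. These tails make the jumps perturbative, and then the order parameter is conserved along characteristics up to errors that are summable over scales. This turns the qualitative hypothesis $E\in\cD$ into polylogarithmic bounds at a scale $N^{-c}$.

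\medskip\noindent{\bf From a polynomial scale to the optimal scale.}
Here we follow only resolvent entries, $T$-variables and loops of length two. The idea of closing the flow at this order appears in \cite{FYY} and \cite{LY}, and our bound \eqref{eq:contract} is a loop-contraction estimate in the sense of \cite{D3,FYY}. Three of our observables are block versions of those introduced for the Anderson model in \cite{OAI}, which we know through the account in \cite[Section 1.2]{YaY}. They are a Laplacian built from $|G_{xy}|^2$, the $\ell^2$-norms of the rows of that kernel, and the real part of the holomorphic loop.

In our setting the initial Laplacian is random, its diffusion constant is unknown, and the lattice may be recurrent. We compare it with the Riccati flow started from its own initial value, in a norm that contains a mass term. We also show that the holomorphic loop decays along the flow. By interpolation this controls the block traces, so the diagonal correction of \cite{OAI,YaY} is not needed.

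\medskip\noindent{\bf Organization.}
Section \ref{sec:model} states the results. Section \ref{sec:proof} reduces them to two lemmas, which are proved in Sections \ref{sec:flow} and \ref{sec:initial}. The appendix contains the facts about the tree.

\medskip\noindent{\bf Notation.}
Constants $c,C$ do not depend on $N$. We write $A\lesssim B$ if $A\le CB$, and $A\preceq B$ if $A\le(\log N)^CB$. The symbols $O(\cdot)$ and $O_\preceq(\cdot)$ are used accordingly. An event holds with high probability (w.h.p.) if, for each $D$, it fails with probability at most $N^{-D}$ for large $N$. The symbol $\|\cdot\|$ is the Euclidean or operator norm, and $\|A\|_{\max}=\max|A_{xy}|$. Inequalities between real symmetric matrices are meant as quadratic forms.

\section{The model and main results}\label{sec:model}

\subsection{The L\'evy band matrix model}

Fix $d\ge1$, $\alpha\in(0,1]$ and $\fc\in(0,1)$. The torus $(\Z/WL\Z)^d$ has $N=(WL)^d$ sites. We divide it into cubes $[a]$ of side $W$, indexed by $a\in(\Z/L\Z)^d$ and called blocks. Each block has $M=W^d$ sites, and $P_a$ is the coordinate projection onto $[a]$. Put $\Pi(\dd u)=\frac\alpha2|u|^{-1-\alpha}\dd u$.

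\begin{definition}[L\'evy band matrices]\label{def:model}
Assume $M\ge N^\fc$. Let $S$ be a symmetric stochastic matrix, invariant under translations by $W\Z^d$, such that
\[
S_{xy}\le(\fc M)^{-1}\ \text{ for all }x,y,\qquad S_{xy}\ge\fc M^{-1}\ \text{ if }|x-y|_\infty\le W .
\]
Let $H$ be real symmetric with independent entries up to symmetry, where $H_{xy}$ is symmetric $\alpha$-stable with L\'evy measure $S_{xy}\Pi$.
\end{definition}

The basic example has i.i.d.\ stable entries in the band $|x-y|_\infty\le W$ and zeros elsewhere. We denote the eigenvalues and unit eigenvectors of $H$ by $\lambda_k$ and $\psi_k$, and we set
\[
G(z)=(H-z)^{-1},\qquad m_a(z)=M^{-1}\Tr P_aG(z),\qquad z\in\C_+ .
\]

Let $R(z)$ be the resolvent at the root of the PWIT. We use three facts from \cite{BCC}. If $S_{xy}\equiv1/N$, then $G_{xx}(z)\to R(z)$ in law for fixed $z$. The variable $R(\ii\eta)$ is purely imaginary. Finally,
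\begin{equation}\label{eq:rde}
R(z)\overset{d}{=}-\Big(z+\sum_k\xi_kR_k(z)\Big)^{-1},
\end{equation}
where the $R_k$ are independent copies of $R$ and $\{\xi_k\}$ is an independent Poisson process of intensity $\frac\alpha2x^{-1-\alpha/2}\dd x$ on $(0,\infty)$. The function $m_\alpha(z)=\E R(z)$ extends continuously to $\R$; see Lemma \ref{lem:tree}.

\begin{definition}[Delocalized phase]
Let $\cD$ be the set of $E\in\R$ such that $\im R(E+\ii\eta)$ does not converge to $0$ in probability as $\eta\downarrow0$.
\end{definition}

\subsection{Main results}

Set $\eta_*=W^{-2}+N^{-1}$ if $d=1$, and $\eta_*=N^{-1}$ if $d\ge2$.

\begin{theorem}[Localization length]\label{thm:deloc}
Let $H$ be as in Definition \ref{def:model}, let $I\subset\cD$ be compact, and let $\e>0$. Then w.h.p.
\[
\max_{k:\lambda_k\in I}\|\psi_k\|_\infty^2\le N^\e\eta_* .
\]
\end{theorem}

Thus any set carrying half the mass of such an eigenvector has at least $N^{-\e}\eta_*^{-1}/2$ sites. In particular, delocalization is complete if $d\ge2$, or if $d=1$ and $W\ge\sqrt N$.

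\begin{theorem}[Local law]\label{thm:local}
In the setting of Theorem \ref{thm:deloc}, w.h.p.\ the bounds
\[
\|G(z)\|_{\max}\le(\log N)^{6/\alpha},\qquad\max_a|m_a(z)-m_\alpha(E)|\le\e
\]
hold simultaneously for all $z=E+\ii\eta$ with $E\in I$ and $N^\e\eta_*\le\eta\le N^{-\e}$.
\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{thm:deloc}]
For small $\e$, apply Theorem \ref{thm:local} with $\e/2$, and use $|\psi_k(x)|^2\le\eta\im G_{xx}(\lambda_k+\ii\eta)$ at $\eta=N^{\e/2}\eta_*$.
\end{proof}

\begin{theorem}[Quantum ergodicity]\label{thm:qe}
In the same setting there is $c>0$ with the following property. If $E\in I$ and $N^\e\eta_*\le\eta\le N^{-\e}L^{-2}$, then w.h.p., for every union of blocks $V$,
\[
\frac1{N\eta}\sum_{k:|\lambda_k-E|\le\eta}\Big|\sum_{x\in V}|\psi_k(x)|^2-\frac{|V|}N\Big|^2\le N^{-c}.
\]
\end{theorem}

For small $\e$ this range of $\eta$ is nonempty if $d\ge2$, or if $d=1$ and $W\ge N^{1/2+\fc}$.

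\begin{proposition}[The delocalized phase]\label{prop:phase}
The set $\cD$ is open and contains $0$. If $\alpha=1$, then $\cD=\R$.
\end{proposition}

Hence the theorems hold near zero energy for every $\alpha\in(0,1]$, and at all bounded energies for Cauchy band matrices. For $\alpha<1$, it is shown in \cite{ABL} that $\cD$ is bounded and contains $\{E:\lambda(E,\alpha)>1\}$, where $\lambda$ is the explicit function of \cite{TBT}. For $\alpha$ near $0$ or $1$, the same work gives a mobility edge $E_{\rm mob}$, and our theorems then cover every compact subset of $(-E_{\rm mob},E_{\rm mob})$. The proofs below do not use \cite{ABL}.

\section{Proof of the main results}\label{sec:proof}

\subsection{Notation and tools}

Fix $\e\in(0,\fc)$, an energy $E\in\cD$, real numbers $E_N\to E$, and $\tau_*$ with $N^{\e/2}\eta_*\le\tau_*\le N^{-\e/2}$. Set
\begin{equation}\label{eq:param}
\gamma=\frac{\alpha}{2-\alpha}\in(0,1],\qquad\tau_0=N^{-\e/1000},\qquad\Psi=\tau_0^{\gamma/8},\qquad K=(\log N)^{5/\alpha}.
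\end{equation}

\begin{definition}[Jump flow]\label{def:flow}
Define $h=h(\tau)>0$ by $\tau=\frac\fc2\int_{|u|\le h}u^2\,\Pi(\dd u)$, so that $h^2\asymp\tau^{1+\gamma}$. For each ordered pair $(x,y)$ of sites in a common block, take an independent Poisson process of labels $\tau\in(\tau_*,1]$ with intensity $\dd\tau/(2Mh(\tau)^2)$. Attach to each label the jump
\[
\pm h(\tau)\,(e_xe_y^\top+e_ye_x^\top)
\]
with an independent uniform sign. These jumps give the $(x,y)$ entry a L\'evy measure at most $S_{xy}\Pi/2$. So $H$ can be realized as their sum plus an independent matrix with independent, symmetric, infinitely divisible entries. For $\tau\in[\tau_*,1]$, let $H_\tau$ be $H$ minus the jumps with labels in $(\tau_*,\tau]$.
\end{definition}

Thus $H_{\tau_*}=H$, and decreasing $\tau$ adds independent jumps. The law of $H_\tau$ is invariant under block translations. Its entries are independent and symmetric, with L\'evy measures between $S_{xy}\Pi/2$ and $S_{xy}\Pi$. Consequently
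\begin{equation}\label{eq:entries}
\P(|(H_\tau)_{xy}|>u)\lesssim S_{xy}u^{-\alpha},\qquad0\le\E e^{\ii u(H_\tau)_{xy}}\le e^{-cS_{xy}|u|^\alpha}.
\end{equation}

From now on $G=(H_\tau-z)^{-1}$, $\eta=\im z$, $m_a=M^{-1}\Tr P_aG$ and $g_x=Ge_x$. The matrix $G$ is complex symmetric and satisfies Ward's identity $GG^*=G^*G=\im G/\eta$. We write $\delta X$ for the change of a quantity $X$ under one jump. The rate of a function $F$ of the jump, per unit of $\log(1/\tau)$, is
\[
\cJ[F]=\frac{\tau}{2Mh^2}\sum_a\sum_{x,y\in[a]}\E_\pm F .
\]

\begin{lemma}[One jump]\label{lem:jump}
Suppose $\eta\gtrsim\tau$. Let $k_{xy}=1+|G_{xx}|+|G_{xy}|+|G_{yy}|$ and $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then
\begin{equation}\label{eq:t}
\delta G=-\sum_{i,j}t_{ij}\,g_ig_j^\top,\qquad\|t\|\lesssim hk_{xy},\qquad\|t\mp h\sigma\|\lesssim h^2k_{xy}^2 .
\end{equation}
Here $i,j$ run over the two endpoints $x,y$, regarded as distinct labels even if $x=y$. Moreover,
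\begin{equation}\label{eq:JG}
\cJ[\delta G]=\tau G\Big(\sum_am_aP_a+\frac1M\sum_aP_aGP_a+\mathsf R\Big)G,
\end{equation}
where $\mathsf R$ is symmetric and block diagonal, and $\sum_y|\mathsf R_{xy}|\lesssim h^2M^{-1}\sum_{y\in[a]}k_{xy}^4$ for $x\in[a]$.
\end{lemma}

\begin{proof}
Let $\mathsf g=(G_{ij})$ be the $2\times2$ minor before the jump and $\mathsf g'$ the minor after it. The resolvent identity gives the formula for $\delta G$, with
\[
t=\pm h\sigma(1\pm h\mathsf g\sigma)^{-1}=\pm h\sigma-h^2\sigma\mathsf g'\sigma .
\]
We claim the bounds in \eqref{eq:t}, together with $\|\E_\pm t+h^2\sigma\mathsf g\sigma\|\lesssim h^4k_{xy}^4$. If $hk_{xy}\le1/4$, expand the first expression for $t$. Otherwise use the second one: since $h^2\lesssim\eta$, all three left sides are $O(1)$. Applying $\cJ$ to the term $h^2\sigma\mathsf g\sigma$ gives the two sums in \eqref{eq:JG}.
\end{proof}

\begin{definition}[$T$-variables and loops]
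For a site $w$ and blocks $a,b$, set
\[
T_w(a)=\frac1M\|P_ag_w\|^2,\qquad Q_{ab}=\frac\tau M\sum_{u\in[a],v\in[b]}|G_{uv}|^2,\qquad q_{ab}=\frac\tau M\sum_{u\in[a],v\in[b]}G_{uv}^2 .
\]
Let $\sd$ be the diagonal matrix of row sums of $Q$, and let $\sL=\sd-Q$. Let $\Delta\ge0$ be the nearest-neighbor graph Laplacian on the blocks.
\end{definition}

We identify a function $f$ on the blocks with the matrix $\sum_af_aP_a$. For real $f$,
\begin{equation}\label{eq:forms}
\ip f{\sL f}=\frac\tau{2M}\|[f,G]\|_\HS^2,\qquad\ip f{(Q-\re q)f}=\frac{2\tau}M\Tr(f\im G\,f\im G)\ge0 .
\end{equation}

\subsection{Proofs of Theorems \ref{thm:local} and \ref{thm:qe}}

\begin{lemma}[Initial estimates]\label{lem:initial}
We have $\im m_\alpha(E)>0$, and there are deterministic numbers $m_*=m_\alpha(E)+o(1)$ such that w.h.p., at $\tau=\tau_0$ and $z=E_N+\tau_0m_*$,
\begin{equation}\label{eq:initial}
\|G\|_{\max}\le K,\qquad\max_a|m_a-m_*|\le M^{-1/3},\qquad\re q\le\tfrac23,\qquad\sL\ge\tau_0^2\Delta .
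\end{equation}
\end{lemma}

\begin{lemma}[Estimates at the end of the flow]\label{lem:flow}
W.h.p., at $\tau=\tau_*$ and $z=E_N+\tau_*m_*$,
\[
\|G\|_{\max}\le2K,\quad\max_a|m_a-m_*|\le\Psi^{0.9},\quad\|q\|\lesssim\Psi^{3/4},\quad Q\le\tau_*\tau_0^{-3}(\Delta+\tau_*)^{-1}+C\Psi^{3/4}.
\]
\end{lemma}

\begin{proof}[\bf Proof of Theorems \ref{thm:local} and \ref{thm:qe}]
We may take $\e<\fc$. By compactness, a probability bound that is uniform in $z$ follows once we treat every sequence $z_N$ in the domain with $\re z_N\to E\in I$. Write $\eta=\im z_N$ and choose
\[
\tau_*=\eta/\im m_\alpha(E),\qquad E_N=\re z_N-\tau_*\re m_\alpha(E).
\]
Then $z'=E_N+\tau_*m_*$ satisfies $z'=z_N+o(\eta)$. By the resolvent identity and Ward's identity,
\[
|G_{xy}(z_N)-G_{xy}(z')|\le o(1)\big(\im G_{xx}(z')\im G_{yy}(z')\big)^{1/2}.
\]
Lemma \ref{lem:flow} now gives $\|G(z_N)\|_{\max}\le3K$ and $m_a(z_N)=m_\alpha(E)+o(1)$ w.h.p. A union bound over an $N^{-10}$-net proves Theorem \ref{thm:local}.

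For Theorem \ref{thm:qe}, take $f=\mathbf1_V-|V|/N$. As a function on the blocks, it is orthogonal to the constants and satisfies $\|f\|_2^2\le N/M$. The spectral gap of $\Delta$ is at least $cL^{-2}$, and $\tau_*\tau_0^{-3}L^2\le\Psi$. Thus \eqref{eq:forms} and Lemma \ref{lem:flow} give
\[
\eta^{-2}\sum_{k:|\lambda_k-\re z_N|\le\eta}\ip{\psi_k}{f\psi_k}^2\lesssim\Tr\big(f\im G(z')f\im G(z')\big)\lesssim\Psi^{3/4}N/\eta .\qedhere
\]
\end{proof}

\section{Dynamical analysis of $T$-variables and loops: Proof of Lemma \ref{lem:flow}}\label{sec:flow}

We condition on a realization of $H_{\tau_0}$ satisfying \eqref{eq:initial}. Put
\[
\tau=\tau_0e^{-s},\qquad z=E_N+\tau m_*,\qquad0\le s\le s_*:=\log(\tau_0/\tau_*)\le\log N .
\]
Then $\eta=\tau\im m_*\asymp\tau$ and $h^2/\tau\lesssim\Psi^8$. A smooth function $X$ of $(s,G)$ satisfies
\[
X_s=X_0+\int_0^s\cG X\,\dd s'+\cM^X_s .
\]
Here $\cG X$ is the derivative between jumps plus $\cJ[\delta X]$, and $\cM^X$ is the compensated sum of jumps.

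\subsection{Reference flows and the stopping time}

Let $\sL_0$ and $q_0$ be the values at $s=0$. Define
\[
\bar\sL=\frac{\sL_0}{e^{-s}+(1-e^{-s})\sL_0},\qquad\hat\sL=\bar\sL+e^{s-s_*},\qquad\bar q=\frac{e^{-s}q_0}{1-(1-e^{-s})q_0}.
\]
These satisfy $\partial_s\bar\sL=\bar\sL-\bar\sL^2$ and $\partial_s\bar q=\bar q^2-\bar q$. Ward's identity gives $\sd_{aa}=\im m_a/\im m_*$, and $|q_{ab}|\le Q_{ab}$. Hence $0\le\sL_0\le3$, $0\le\bar\sL\le3$ and $\|q_0\|\le2$. Since $\re q_0\le2/3$, we get $\|\bar q\|\le6e^{-s}$.

Let $\lambda$ be an eigenvalue of $\sL_0$, and let $\bar\lambda,\hat\lambda$ be the corresponding eigenvalues of $\bar\sL,\hat\sL$. Then $\bar\lambda\ge\lambda/(e^{-s}+\lambda)$ and $\hat\lambda\ge(\lambda+e^{-s_*})/(e^{-s}+\lambda)$. Using $\sL_0\ge\tau_0^2\Delta$, we obtain
\begin{equation}\label{eq:ref}
1-\bar\sL\le\Theta,\qquad\hat\sL^{-1}\le1+\Theta,\qquad\Theta:=e^{-s}(\sL_0+e^{-s_*})^{-1}\le\tau\tau_0^{-3}(\Delta+\tau_*)^{-1}.
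\end{equation}
Fourier summation on the torus gives
\[
\frac1M(\Delta+\tau_*)^{-1}_{aa}\lesssim\frac1{N\tau_*}+\frac{\mathbf1_{d=1}}{W\sqrt{\tau_*}}+\frac{\log N}M\lesssim N^{-\e/4}.
\]
This is the point where the scale $\eta_*$ enters. The entries of a positive semidefinite matrix are bounded by its largest diagonal entry, so
\begin{equation}\label{eq:green}
\ip f{\Theta f}\le\tau M\Psi^4\|f\|_1^2 .
\end{equation}

Next define
\[
\theta_a=m_a-m_*,\qquad p_w=\tau MT_w,\qquad U_w=\frac{\|p_w\|_2^2}{\tau M},\qquad Y=\hat\sL^{-1/2}(\sL-\bar\sL)\hat\sL^{-1/2}.
\]
Let $\zeta$ be the minimum of $s_*$ and the first time at which one of the following bounds fails:
\begin{equation}\label{eq:boot}
\begin{gathered}
\|G\|_{\max}\le2K,\qquad\max_{w,a}T_w(a)\le\Psi^2,\qquad\max_wU_w\le\Psi^{2.2},\\
\|\theta\|_\infty\le\Psi^{0.9},\qquad\|Y\|\le\Psi^{3/4},\qquad\|q-\bar q\|\le\Psi^{3/4}.
\end{gathered}
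\end{equation}
At $s=0$ we have $T_w(a)+U_w\preceq(M\tau_0)^{-1}\le\Psi^4$, $\|\theta\|_\infty\le\Psi$ and $Y=q-\bar q=0$. We will show that w.h.p.\ all the bounds \eqref{eq:boot} hold strictly on the closed interval $[0,\zeta]$. Right continuity then forces $\zeta=s_*$. Lemma \ref{lem:flow} follows from \eqref{eq:boot}, \eqref{eq:ref}, $Q=\sd-\sL$ and $e^{-s_*}\le\Psi$.

\subsection{Estimates for the terms in the evolution equations}

All drift and jump estimates below are evaluated at states satisfying \eqref{eq:boot}. In particular, they apply to a jump at time $\zeta$.

\begin{lemma}\label{lem:mart}
Let $X$ be a matrix with at most $N$ rows and columns. Suppose that all possible jumps satisfy $\|\delta X\|\le\beta$, and that $\|\cJ[\delta X^*\delta X]\|$ and $\|\cJ[\delta X\delta X^*]\|$ are at most $\beta^2$. Then w.h.p.\ $\sup_{s\le\zeta}\|\cM^X_s\|\le\beta(\log N)^2$.
\end{lemma}

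\begin{proof}
This is the usual trace exponential argument; see \cite{Tro}. Replace $X$ by its Hermitian dilation and scale so that $\beta=1$. By the Golden--Thompson inequality and $e^u\le1+u+u^2$ for $|u|\le1$,
\[
\cJ\big[\Tr e^{\cM+\delta X}-\Tr e^\cM-\Tr(e^\cM\delta X)\big]\le\Tr\big(e^\cM\cJ[\delta X^2]\big)\le\Tr e^\cM .
\]
So $e^{-s}\Tr e^{\cM_s}$, stopped at $\zeta$, is a supermartingale. The maximal inequality concludes the proof.
\end{proof}

For a vector $X$, the variance hypothesis follows from $\cJ\|\delta X\|^2\le\beta^2$. We use the lemma polynomially many times and work on the intersection of the resulting events.

By \eqref{eq:boot} and Ward's identity,
\begin{equation}\label{eq:ward}
\|G\|\lesssim\tau^{-1},\quad\|g_x\|^2\preceq\tau^{-1},\quad\|P_aG\|_\HS^2\lesssim M/\tau,\quad\|p_w\|_1\preceq1,\quad\sd=1+O(\Psi^{0.9}),\quad\sL\le2\hat\sL .
\end{equation}
Also $\|P_aGP_a\|_\HS^2=M\sum_{w\in[a]}T_w(a)\le M^2\Psi^2$. This gives the contraction estimate
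\begin{equation}\label{eq:contract}
\|GP_a\|^2=\|G^*P_a\|^2=\eta^{-1}\|P_a(\im G)P_a\|\lesssim M\Psi/\tau .
\end{equation}
Between jumps $\partial_sG=-\tau m_*G^2$. Thus \eqref{eq:JG} yields
\begin{equation}\label{eq:drift}
\cG G=\tau G\sD G,\qquad\sD=\sum_a\theta_aP_a+\sD',\qquad\|\sD'\|\lesssim\Psi,\qquad\|\sD\|\lesssim\Psi^{0.9},
\end{equation}
where $\sD$ is block diagonal.

Let $\delta^0G=\mp h(g_xg_y^\top+g_yg_x^\top)$. Both $\delta G$ and $\delta G-\delta^0G$ have the form \eqref{eq:t}, with coefficients $O_\preceq(h)$ and $O_\preceq(h^2)$ respectively. For nonnegative functions $F,F'$ on the sites we have $\cJ[h^2(F(x)+F(y))]=\tau\sum_xF(x)$ and
\begin{equation}\label{eq:var}
\cJ\Big[\sum_{i,j}|t_{ij}|^2F(i)F'(j)\Big]\preceq\frac\tau M\sum_a\sum_{x,y\in[a]}F(x)F'(y)+\tau h^2\sum_xF(x)F'(x).
\end{equation}

\subsection{Step 1: Entries, block traces and $T$-variables}

By \eqref{eq:ward} and \eqref{eq:drift}, $|\cG G_{uv}|\preceq\Psi^{0.9}$. Also $|\delta G_{uv}|\preceq h$. Taking $F(x)=|G_{ux}|^2$ and $F'(y)=|G_{vy}|^2$ in \eqref{eq:var} gives
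\[
\cJ|\delta G_{uv}|^2\preceq\tau(\Psi^2+h^2)\|g_u\|^2\preceq\Psi^2 .
\]
So the martingale part of each entry is $O_\preceq(\Psi)$, and $\|G\|_{\max}\le K+o(1)$ on $[0,\zeta]$.

Averaging the diagonal entries over a block, and using $\|\sD'\|\lesssim\Psi$, we get
\[
\theta_s=\int_0^sq\,\theta\,\dd s'+O_\preceq(\Psi)\quad\text{in }\ell^\infty .
\]
We have $\|q\|_{\infty\to\infty}\le2$ and $\|q\|_{2\to2}\le6e^{-s}+\Psi^{3/4}$. By the Riesz--Thorin theorem, for each fixed $r\ge2$,
\[
\int_0^\zeta\|q\|_{r\to r}\,\dd s\le2\int_0^{s_*}(6e^{-s}+\Psi^{3/4})^{2/r}\dd s\lesssim1 .
\]
Gr\"onwall's inequality in $\ell^r$ gives $\|\theta\|_\infty\le\|\theta\|_r\preceq N^{1/r}\Psi$. For large $r$ this is at most $\Psi^{0.95}$.

Now consider the vector $X=M^{-1/2}P_ag_w$, whose squared norm is $T_w(a)$. By \eqref{eq:contract} and \eqref{eq:drift},
\[
\|\cG X\|\le\tau M^{-1/2}\|P_aG\|\,\|\sD\|\,\|g_w\|\preceq\Psi^{1.4}.
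\]
Its jumps satisfy $\|\delta X\|\preceq h\Psi$. Taking $F(x)=T_x(a)$ and $F'(y)=|G_{yw}|^2$ in \eqref{eq:var}, we find
\[
\cJ\|\delta X\|^2\preceq\frac{(Qp_w)(a)}{\tau M}+h^2\Psi^2\lesssim\Psi^{2.2}.
\]
The last step uses the Cauchy--Schwarz inequality, the bound on $U$, and the fact that row $a$ of $Q$ is the average of $p_u$ over $u\in[a]$. Therefore $T_w(a)\preceq\Psi^{2.2}$ on $[0,\zeta]$.

\subsection{Step 2: The $\ell^2$-norm of the $T$-variables}

Fix $w$, and write $U=U_w$ and $p(a)=p_w(a)=\tau\|P_ag_w\|^2$. Then
\[
\cG p(a)=-p(a)+2\tau^2\re\ip{g_w}{P_aG\sD g_w}+\tau\cJ\|P_a\delta g_w\|^2 .
\]
The middle term has $\ell^1$-norm at most $2\tau^2\|g_w\|\|G\sD g_w\|\preceq\Psi^{0.9}$. Replacing $\delta G$ by $\delta^0G$ in the last term changes it in $\ell^1$ by
\[
O_\preceq\big(\cJ[h^3(|G_{xw}|^2+|G_{yw}|^2)]\big)=O_\preceq(h).
\]
After this replacement, the last term equals
\[
(Qp)(a)+\frac{\tau^2}M\re\sum_b\sum_{x,y\in[b]}\overline{G_{yw}}\,G_{xw}\ip{g_x}{P_ag_y}.
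\]
Test the second summand against $f$ with $\|f\|_\infty\le1$. By \eqref{eq:contract}, the result is at most
\[
\frac{\tau^2}M\sum_b\|P_bg_w\|^2\|GP_b\|^2\preceq\Psi .
\]
Hence $\|\cG p+\sL p\|_1\preceq\Psi^{0.9}$.

Write $\delta p=\ell+\kappa$, where $\ell(a)=2\tau\re\ip{g_w}{P_a\delta g_w}$ and $\kappa(a)=\tau\|P_a\delta g_w\|^2$. Put $F(i)=\sum_a|\ip{P_ag_w}{g_i}|^2$. Then
\[
\|\ell\|_2^2\lesssim\tau^2\sum_{i,j}|t_{ij}|^2F(i)|G_{jw}|^2,\qquad F(i)\preceq\frac{M\Psi^2}\tau,\qquad\sum_iF(i)=\sum_a\|G^*P_ag_w\|^2\preceq\frac{M\Psi}{\tau^2},
\]
where the last sum over $i$ runs over all sites. For the quadratic part,
\[
\|\kappa\|_\infty\preceq\tau Mh^2\Psi^2,\qquad\|\kappa\|_1\preceq h^2(|G_{xw}|^2+|G_{yw}|^2),\qquad\cJ\|\kappa\|_1\preceq1 .
\]
Using \eqref{eq:var} for $\ell$, and $\|\kappa\|_2^2\le\|\kappa\|_\infty\|\kappa\|_1$, we conclude that
\begin{equation}\label{eq:dp}
\|\delta p\|_2^2\preceq\tau Mh^2\Psi^2,\qquad\cJ\|\delta p\|_2^2\preceq\tau M\Psi^3 .
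\end{equation}

Since $\|p\|_\infty\le\tau M\Psi^2$, these estimates give
\[
\cG U=U+\frac{2\ip p{\cG p}+\cJ\|\delta p\|_2^2}{\tau M}=U-\frac{2\ip p{\sL p}}{\tau M}+O_\preceq(\Psi^{2.9}).
\]
From $\|\sL-\bar\sL\|\le4\Psi^{3/4}$, \eqref{eq:ref} and \eqref{eq:green} we get the Nash-type inequality
\[
\ip p{\sL p}\ge\tfrac12\|p\|_2^2-\tau M\Psi^4\|p\|_1^2 .
\]
Thus $\cG U\preceq\Psi^{2.9}$. By \eqref{eq:boot} and \eqref{eq:dp}, $|\delta U|\lesssim\Psi^{1.1}\|\delta p\|_2/\sqrt{\tau M}$. So the martingale part of $U$ is $O_\preceq(\Psi^{2.6})$, and $U\preceq\Psi^{2.6}$ on $[0,\zeta]$.

\subsection{Step 3: The Laplacian}

Let $f$ be a real function on the blocks. Put $\sC=[f,G]$, $\cc_x=\sC e_x$ and $\sL(f)=\ip f{\sL f}$. We bound every drift error by a small multiple of $\sL(f)$ itself.

\medskip\noindent{\bf The drift.}
Since $f$ commutes with $\sD$, we have $[f,G\sD G]=\sC\sD G+G\sD\sC$. So \eqref{eq:forms} and \eqref{eq:drift} give
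\[
\cG\sL(f)=-\sL(f)+O(\Psi^{0.9})\sL(f)+\frac\tau{2M}\cJ\|[f,\delta G]\|_\HS^2 .
\]
For $i,j$ in a common block,
\begin{equation}\label{eq:Z}
Z_{ij}:=[f,g_ig_j^\top]=\cc_ig_j^\top-g_i\cc_j^\top,\qquad\|Z_{ij}\|_\HS^2\preceq\tau^{-1}(\|\cc_i\|^2+\|\cc_j\|^2).
\end{equation}
Hence replacing $\delta G$ by $\delta^0G$ costs $O_\preceq(h)\sL(f)$. After this replacement the last term becomes
\begin{equation}\label{eq:main}
\frac{\tau^2}{2M^2}\sum_a\sum_{x,y\in[a]}\big(\|Z_{xy}\|_\HS^2+\re\ip{Z_{xy}}{Z_{yx}}\big).
\end{equation}
The crossing term satisfies
\[
|\ip{Z_{xy}}{Z_{yx}}|\le(\|\cc_x\|^2+\|\cc_y\|^2)|\ip{g_x}{g_y}|+|\ip{\cc_x}{g_y}|^2+|\ip{\cc_y}{g_x}|^2 .
\]
By Ward's identity and \eqref{eq:contract},
\[
\frac1M\sum_{y\in[a]}|\ip{g_x}{g_y}|\lesssim\frac\Psi\tau,\qquad\frac1M\sum_{y\in[a]}|\ip{\cc_x}{g_y}|^2\lesssim\frac\Psi\tau\|\cc_x\|^2 .
\]
So the crossing term contributes $O(\Psi)\sL(f)$ to \eqref{eq:main}.

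The other term in \eqref{eq:main} equals $\frac12\sum_{a,a',b}Q_{aa'}Q_{a'b}(f_a-f_b)^2$. All its summands are nonnegative, so inserting $\sd_{a'a'}^{-1}$ changes it by a factor $1+O(\Psi^{0.9})$. The result is the quadratic form of
\[
\sd-Q\sd^{-1}Q=2\sL-\sL\sd^{-1}\sL .
\]
Since $\sL^2\le3\sL$, we have proved
\begin{equation}\label{eq:riccati}
\cG\sL=\sL-\sL^2+\mathsf E,\qquad\pm\mathsf E\le C\Psi^{0.9}\sL .
\end{equation}

\medskip\noindent{\bf The martingale.}
For an $N\times N$ matrix $B$, define $\omega^B(a)=\frac\tau M\sum_{u\in[a]}\sum_vB_{uv}\delta G_{uv}$. By \eqref{eq:t},
\[
|\omega^B(a)|\le\frac\tau M\sum_{i,j}|t_{ij}|\,\|P_ag_i\|\,\|P_aBg_j\| .
\]
Write $\|\omega\|_\star^2=\|\omega\|_2^2+\tau M\Psi^4\|\omega\|_1^2$. We use $\|P_ag_i\|^2\le M\Psi^2$ for the first norm, and the Cauchy--Schwarz inequality with $\|g_i\|^2\preceq\tau^{-1}$ for the second. This gives
\[
\|\omega^B\|_\star^2\preceq\frac{\tau^2\Psi^2}Mh^2(\|Bg_x\|^2+\|Bg_y\|^2).
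\]
Since $\|Bg_x\|^2\preceq\tau^{-1}\|B\|_\HS^2$ and $\sum_x\|Bg_x\|^2\lesssim\tau^{-2}\|B\|_\HS^2$, we obtain
\begin{equation}\label{eq:omega}
\|\omega^B\|_\star^2\preceq h^2\Psi^2\frac\tau M\|B\|_\HS^2,\qquad\cJ\|\omega^B\|_\star^2\preceq\Psi^2\frac\tau M\|B\|_\HS^2 .
\end{equation}

Split $\delta\sL=\delta_1\sL+\delta_2\sL$ into its linear and quadratic parts in $\delta G$, and split $\delta Y$ accordingly. We have $(\delta_1\sL)f=2\re\omega^{B}$, where $B$ is the entrywise conjugate of $\sC$. By \eqref{eq:ref} and \eqref{eq:green}, $\|\hat\sL^{-1/2}\omega\|_2\le\|\omega\|_\star$. Take $f=\hat\sL^{-1/2}\phi$ with $\|\phi\|_2=1$, so that $\sL(f)\le2$. Then \eqref{eq:omega} gives
\[
\|\delta_1Y\|\preceq h\Psi,\qquad\|\cJ[(\delta_1Y)^2]\|\preceq\Psi^2 .
\]
For the quadratic part, \eqref{eq:Z} gives
\[
0\le\ip f{(\delta_2\sL)f}\preceq h^2M^{-1}(\|\cc_x\|^2+\|\cc_y\|^2).
\]
Thus $\delta_2Y\ge0$, $\|\delta_2Y\|\preceq h^2/\tau$ and $\|\cJ[\delta_2Y]\|\preceq1$. It follows that $\|\cJ[(\delta_2Y)^2]\|\preceq h^2/\tau\lesssim\Psi^8$. Lemma \ref{lem:mart} now yields $\|\cM^Y\|\preceq\Psi$.

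\medskip\noindent{\bf Conclusion.}
The matrices $\bar\sL,\hat\sL$ at all times commute, and $\partial_s\hat\sL=\hat\sL-\bar\sL^2$. So \eqref{eq:riccati} becomes
\[
\cG Y=-AY-YA-Y\hat\sL Y+O(\Psi^{0.9}),\qquad A=\bar\sL-\tfrac12\bar\sL^2\hat\sL^{-1},\qquad0\le A\le3 .
\]
The linear part generates contractions in operator norm. Duhamel's formula for $Y-\cM^Y$ gives $\|Y\|\preceq\Psi+\Psi^{3/2}+\Psi^{0.9}$ on $[0,\zeta]$.

\subsection{Step 4: The holomorphic loop}

We have
\[
\cG q_{ab}=-q_{ab}+\frac{2\tau^2}M\sum_{u\in[a],v\in[b]}G_{uv}(G\sD G)_{uv}+\frac\tau M\sum_{u\in[a],v\in[b]}\cJ[(\delta G_{uv})^2].
\]
Each term is symmetric in $a,b$, so its operator norm is at most its largest absolute row sum. For the middle term these row sums are at most
\[
2\tau^2M^{-1}\|P_aG\|_\HS\|P_aG\sD G\|_\HS\lesssim\Psi^{0.9}.
\]
Replacing $\delta G$ by $\delta^0G$ in the last term gives an error with row sums
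\[
O_\preceq\big(M^{-1}\cJ[h^3(\|P_ag_x\|^2+\|P_ag_y\|^2)]\big)=O_\preceq(h).
\]
After this replacement the last term equals
\[
(q^2)_{ab}+\frac{\tau^2}{M^2}\sum_{a'}\sum_{x,y\in[a']}(GP_aG)_{xy}(GP_bG)_{xy}.
\]
By \eqref{eq:ward} and \eqref{eq:contract},
\[
\sum_{a'}\|P_{a'}GfGP_{a'}\|_\HS^2\lesssim\frac{M\Psi}\tau\|fG\|_\HS^2\lesssim\frac{M^2\Psi}{\tau^2}\|f\|_2^2 .
\]
By the Cauchy--Schwarz inequality, the second summand therefore has operator norm $O(\Psi)$. Thus $\cG q=q^2-q+O(\Psi^{0.9})$.

Split $\delta q=\delta_1q+\delta_2q$ as before. Since $(\delta_1q)f=2\omega^{Gf}$ and $\frac\tau M\|Gf\|_\HS^2\lesssim\|f\|_2^2$, the bound \eqref{eq:omega} gives $\|\delta_1q\|\preceq h\Psi$ and $\|\cJ[\delta_1q^*\delta_1q]\|\preceq\Psi^2$. The absolute row and column sums of $\delta_2q$ are at most
\[
n_a:=\frac\tau M\|P_a\delta G\|_\HS^2\preceq h^2(T_x(a)+T_y(a)).
\]
So $n_a\preceq h^2\Psi^2$ and $\cJ[n_a]\preceq1$. Schur's inequality $\|(\delta_2q)f\|_2^2\le(\max_an_a)\sum_bn_b|f_b|^2$ shows that $\delta_2q$ obeys the same two bounds as $\delta_1q$. Since $\delta q$ is symmetric, $\delta q\,\delta q^*$ is the complex conjugate of $\delta q^*\delta q$. Lemma \ref{lem:mart} gives $\|\cM^q\|\preceq\Psi$.

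Finally,
\[
\|q^2-\bar q^2\|\le(12e^{-s}+\Psi^{3/4})\|q-\bar q\|,
\]
and the coefficient has a bounded integral over $[0,s_*]$. Duhamel's formula and Gr\"onwall's inequality give $\|q-\bar q\|\preceq\Psi^{0.9}$ on $[0,\zeta]$. Every bound in \eqref{eq:boot} has now been improved, and Lemma \ref{lem:flow} follows.\qed

\section{Conservation of the order parameter: Proof of Lemma \ref{lem:initial}}\label{sec:initial}

In this section $\tau\in[\tau_*,1]$ and $z$ are independent variables, with $|z|\le C$ and $\eta\ge\tau_0^2$. All estimates are uniform in these deterministic parameters. Let
\[
\varphi(w)=\frac{\im w}{|w+\ii|^2},\qquad\bar m(\tau,z)=\frac1N\sum_x\E G_{xx},\qquad v(\tau,z)=\frac1N\sum_x\E\varphi(G_{xx}).
\]
On $\overline\C_+$ the function $\varphi$ has bounded derivatives and satisfies $0\le\varphi(w)\le\im w\wedge1$. Moreover $4\varphi(w)=\cosh^{-2}(\varrho/2)$, where $\varrho$ is the hyperbolic distance from $w$ to $\ii$. The Schwarz--Pick lemma therefore gives a Harnack inequality:
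\begin{equation}\label{eq:harnack}
v(\tau,z)\asymp v(\tau,z')\quad\text{if $z$ and $z'$ are at bounded hyperbolic distance.}
\end{equation}

\subsection{Large entries and concentration}

Write $H_\tau=H^>+H^<$, where $H^>$ keeps the entries of modulus greater than a large constant $k_0$. Let $\Lambda_0$ be the set of sites whose row in $H^>$ vanishes.

\begin{lemma}\label{lem:large}
W.h.p.\ the following hold.
\begin{enumerate}
\item[(a)] $\|H^<\|\le(\log N)^2$.
\item[(b)] Each connected component of the graph of $H^>$ has at most $(\log N)^2$ sites.
\item[(c)] For neighboring blocks $a\ne b$, the sum of $(H_\tau)_{xy}^2$ over $x\in[a]\cap\Lambda_0$ and $y\in[b]\cap\Lambda_0$ is at least $cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:entries}, $H^<$ has bounded centered entries, and its variances have bounded row sums. So (a) follows from the matrix Bernstein inequality \cite{Tro}. The degrees in $H^>$ are sums of independent Bernoulli variables of total mean $O(k_0^{-\alpha})\le1/2$. The subcritical exploration of a component has exponential tails, which gives (b).

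By Chernoff's bound, each block has $O(Mk_0^{-\alpha})$ sites outside $\Lambda_0$. The pairs in $[a]\times[b]$ have total $S$-weight at least $\fc M/2$. For large $k_0$, the pairs in (c) therefore have weight at least $\fc M/4$. Given $H^>$, their entries are independent, and each exceeds $1$ in modulus with probability at least $cS_{xy}$. Chernoff's bound gives (c).
\end{proof}

\begin{lemma}\label{lem:conc}
W.h.p., for every block $a$,
\[
|m_a-\bar m|\le M^{-1/3},\qquad\Big|\frac1M\sum_{u\in[a]}\varphi(G_{uu})-v\Big|\le M^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $X$ be either block average. By translation invariance, its mean is $\bar m$ or $v$. Let $X^{(w)}$ be the same average for $G^{(w)}=G-g_wg_w^\top/G_{ww}$, which does not depend on row $w$. Since $|G_{ww}|\ge\eta\|g_w\|^2$,
\[
|X-X^{(w)}|\lesssim\frac{\pi_w}{M\eta},\qquad\pi_w:=\frac{\|P_ag_w\|^2}{\|g_w\|^2}\le1 .
\]

We bound $\sum_w\pi_w$ on the event of Lemma \ref{lem:large}. Put $B=G(H^>-\ii)$. Then
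\[
B=1+G(z-\ii-H^<),\qquad B^{-1}=1+(H^>-\ii)^{-1}(H^<-z+\ii),
\]
so $\|B\|\preceq\eta^{-1}$ and $\|B^{-1}\|\preceq1$. The vector $B^{-1}g_w=(H^>-\ii)^{-1}e_w$ is supported on the component $\mathcal C(w)$ of $w$. Hence $\pi_w\le\|B^{-1}\|^2\|P_aB\mathbf1_{\mathcal C(w)}\|_\HS^2$. By (b),
\[
\sum_w\pi_w\preceq\|P_aB\|_\HS^2\preceq M\eta^{-2}.
\]
Thus $V:=\sum_w|X-X^{(w)}|^2\preceq M^{-1}\eta^{-4}$ w.h.p., and $V\le N^C$ always.

Order the sites, and let $\E_w$ denote conditioning on the entries with both indices at most $w$. The martingale differences of $X$ are $(\E_w-\E_{w-1})(X-X^{(w)})$. Stein's inequality \cite{Ste} states that
\[
\Big\|\Big(\sum_w|\E_wf_w|^2\Big)^{1/2}\Big\|_{L^r}\le C_r\Big\|\Big(\sum_w|f_w|^2\Big)^{1/2}\Big\|_{L^r},\qquad1<r<\infty .
\]
Together with Burkholder's inequality, it gives $\|X-\E X\|_{L^r}\le C_r\|V^{1/2}\|_{L^r}\preceq M^{-1/2}\eta^{-2}$ for each fixed $r$. Since $\eta\ge M^{-1/500}$, Markov's inequality finishes the proof.
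\end{proof}

\subsection{Tails of the resolvent entries}

The next proof uses the Gaussian linearization of stable quadratic forms from \cite{BG13}.

\begin{lemma}\label{lem:tail}
Fix $\rho>0$ and suppose $v(\tau,z)\ge\rho$. Then, for each $D$, large $N$, all $x,y$ and all $u\ge1$,
\[
\P(|G_{xy}|\ge u)\le C\exp(-c\rho u^{\alpha/2})+N^{-D}.
\]
In particular, every fixed moment of $G_{xy}$ is bounded, and $\|G\|_{\max}\le K$ w.h.p.
\end{lemma}

\begin{proof}
It suffices to bound the $2\times2$ minor $\mathsf g$ on distinct sites $x,y$. Let $G'$ be the resolvent with these two sites removed, and let $B=(\im G')^{1/2}$, which is a real matrix. Let $\mathbf r_x,\mathbf r_y$ be the two rows of $H_\tau$ restricted to the other sites. By Schur's formula, $-\im\mathsf g^{-1}$ dominates the Gram matrix of $B\mathbf r_x$ and $B\mathbf r_y$. Taking the trace of the inverse Gram matrix, we get
\[
\|\mathsf g\|\le D_x^{-2}+D_y^{-2}.
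\]
Here $D_x=\|PB\mathbf r_x\|$, where $P$ is the projection onto $(B\mathbf r_y)^\perp$, and $D_y$ is defined symmetrically.

Let $x\in[a]$, and let $\xi$ be an independent standard Gaussian vector. The row $\mathbf r_x$ is independent of $B$ and $P$. By \eqref{eq:entries},
\begin{equation}\label{eq:gauss}
\E_{\mathbf r_x}e^{-uD_x^2/2}=\E_\xi\E_{\mathbf r_x}e^{\ii\sqrt u\ip{BP\xi}{\mathbf r_x}}\le\E_\xi e^{-cu^{\alpha/2}F(\xi)},\qquad F(\xi)=\frac1M\sum_{w\in[a]\setminus\{x,y\}}|(BP\xi)_w|\wedge1 .
\end{equation}
The variances $(BPB)_{ww}$ differ from $\im G_{ww}$ by a total of $O(1/\eta)$ in $\ell^1$. So Lemma \ref{lem:conc} shows that w.h.p.
\[
\E_\xi F\gtrsim\frac1M\sum_{w\in[a]\setminus\{x,y\}}(BPB)_{ww}\wedge1\ge\frac\rho2 .
\]
The last inequality is an event depending only on $B$ and $P$. The function $F$ is Lipschitz with constant $(M\eta)^{-1/2}$. On that event, Gaussian concentration bounds \eqref{eq:gauss} by $e^{-c\rho u^{\alpha/2}}+e^{-c\rho^2M\eta}$. Finally, $\P(D_x^{-2}\ge u/2)\le e\,\E e^{-uD_x^2/2}$. The moment bounds follow because $|G_{xy}|\le\eta^{-1}$.
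\end{proof}

\subsection{Characteristics}

\begin{lemma}\label{lem:char}
Fix $\rho,c_0>0$, and let $\bar\tau=\bar\tau_N\to0$. Suppose that $\tau_*\le\tau_1\le\bar\tau$, $|z_1|\le C$, $\im z_1\ge c_0(\tau_1\vee\tau_0)$ and $v(\tau_1,z_1)\ge\rho$. Then there is $z_2$ such that, uniformly,
\[
z_2=z_1+(\bar\tau-\tau_1)\big(\bar m(\tau_1,z_1)+o(1)\big),\qquad(\bar m,v)(\bar\tau,z_2)=(\bar m,v)(\tau_1,z_1)+o(1).
\]
\end{lemma}

\begin{proof}
Let $F$ be the identity or $\varphi$, and put $\Phi=N^{-1}\sum_w\E F(G_{ww})$. Let $\bar m\cdot\nabla$ denote the derivative in $z$ in the direction $\bar m$. We claim that
\begin{equation}\label{eq:burgers}
\tau\,|\partial_\tau\Phi+\bar m\cdot\nabla\Phi|\lesssim\tau^\gamma+M^{-1/3}\qquad\text{whenever }v\ge\rho/2,\ \ \eta\gtrsim\tau\vee\tau_0 .
\end{equation}

By Definition \ref{def:flow}, $-\tau\partial_\tau\Phi=N^{-1}\sum_w\E\cJ[\delta F(G_{ww})]$. We expand $F$ to first order, and we write the bracket in \eqref{eq:JG} as $\bar m+\mathsf E$. The scalar $\bar m$ contributes exactly $\tau\bar m\cdot\nabla\Phi$. Since $\mathsf E$ is symmetric,
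\[
\sum_w|(G\mathsf EG)_{ww}|\le\sum_x\|g_x\|^2\sum_y|\mathsf E_{xy}| .
\]
For $x\in[a]$, Lemma \ref{lem:jump} gives
\[
\sum_y|\mathsf E_{xy}|\lesssim|m_a-\bar m|+\frac1{\eta\sqrt M}+\frac{h^2}M\sum_{y\in[a]}k_{xy}^4 .
\]
Now use $\|g_x\|^2=\im G_{xx}/\eta$ and Lemmas \ref{lem:conc} and \ref{lem:tail}. They show that $\mathsf E$ contributes $O(M^{-1/3}+h^2)$.

By \eqref{eq:t}, the Taylor remainder is bounded by a constant times
\[
|\delta G_{ww}|^2\lesssim h^2|G_{wx}|^2|G_{wy}|^2+h^4k_{xy}^4\big(|G_{wx}|^4+|G_{wy}|^4\big).
\]
Apply $\cJ$, average over $w$, and use $\sum_w|G_{wx}|^4\le\|g_x\|^4$. Lemma \ref{lem:tail} bounds the expectation by
\[
C\tau\eta^{-2}(M^{-1}+h^2)\lesssim M^{-1/3}+\tau^\gamma .
\]
This proves \eqref{eq:burgers}.

Solve $z'(\tau)=\bar m(\tau,z(\tau))$ forward from $z(\tau_1)=z_1$. As long as $v\ge\rho/2$ on this curve, we have $\im\bar m\ge\rho/2$, and $|\bar m|\lesssim1$ by Lemma \ref{lem:tail}. In particular $\eta\gtrsim\tau\vee\tau_0$ there. By \eqref{eq:burgers}, $\bar m$ and $v$ then change by $O(\bar\tau^\gamma+M^{-1/3}\log N)=o(1)$. By continuity the curve reaches $\bar\tau$, and we take $z_2=z(\bar\tau)$.
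\end{proof}

\begin{lemma}\label{lem:order}
Let $E\in\cD$, $c_0\in(0,1]$ and $\delta_N\to0$. Then $\im m_\alpha(E)>0$, and there is $\rho>0$ such that, for large $N$,
\[
v(\tau,z)\ge\rho,\qquad\bar m(\tau,z)=m_\alpha(E)+o(1),
\]
uniformly for $\tau_*\le\tau\le\delta_N$, $|z-E|\le\delta_N$ and $\im z\ge c_0(\tau\vee\tau_0)$.
\end{lemma}

\begin{proof}
Write $\mu=m_\alpha(E)$. The variables $R(E+\ii\eta)$ are tight by Lemma \ref{lem:tree}. Since $E\in\cD$, there are $\eta_j\downarrow0$ with $\E\varphi(R(E+\ii\eta_j))\ge c$. In particular $\im\mu\ge c$.

Recall that $H_{\tau_*}=H$. By Lemmas \ref{lem:tree} and \ref{lem:global}, we can choose $\bar\tau=\eta_{j(N)}\to0$ so slowly that $\bar\tau\ge\delta_N\vee(\log N)^{-1}$ and
\[
v(\tau_*,E+\ii\bar\tau)\gtrsim1,\qquad\bar m(\tau_*,E+\bar\tau w)\to\mu\quad\text{locally uniformly in }w\in\C_+ .
\]
For fixed $w$, \eqref{eq:harnack} allows us to apply Lemma \ref{lem:char} at $(\tau_*,E+\bar\tau w)$. We obtain points $w_N\to w+\mu$ with
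\[
\bar m(\bar\tau,E+\bar\tau w_N)\to\mu,\qquad v(\bar\tau,E+\bar\tau w_N)\gtrsim1 .
\]
Holomorphic self-maps of $\C_+$ form a normal family. So the identity theorem and \eqref{eq:harnack} show that, uniformly for $w$ in any compact $\mathcal K\subset\C_+$,
\begin{equation}\label{eq:top}
\bar m(\bar\tau,E+\bar\tau w)\to\mu,\qquad v(\bar\tau,E+\bar\tau w)\ge c(\mathcal K)>0 .
\end{equation}

Let $\Omega$ be the region in the statement with $\delta_N$ replaced by $\bar\tau$. It is convex and contains $(\bar\tau,E+\ii\bar\tau)$. Put
\[
\mathcal K_0=\{w:|w|\le|\mu|+2,\ \im w\ge c_0\wedge\tfrac12\im\mu\},\qquad\rho=c(\mathcal K_0)/2 .
\]
Suppose that $(\tau,z)\in\Omega$ and $v(\tau,z)\ge\rho$. Lemma \ref{lem:char} gives a point $z_2=E+\bar\tau w$ with
\[
w=\frac{z-E}{\bar\tau}+\Big(1-\frac\tau{\bar\tau}\Big)\big(\bar m(\tau,z)+o(1)\big).
\]
Since $\im\bar m\ge\rho$ and $|\bar m|\lesssim1$, the point $w$ lies in a fixed compact subset of $\C_+$. By \eqref{eq:top}, $\bar m(\tau,z)=\mu+o(1)$. This implies $w\in\mathcal K_0$, and hence $v(\tau,z)\ge2\rho-o(1)$.

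So the continuous function $v$ never equals $\rho$ on $\Omega$. It is at least $2\rho$ at $(\bar\tau,E+\ii\bar\tau)$. Therefore $v\ge\rho$ on all of $\Omega$, and both claims follow.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:initial}]
By Lemma \ref{lem:order}, $\bar m(\tau_0,E_N+\tau_0w)\to m_\alpha(E)$ locally uniformly in $w\in\C_+$. Hurwitz's theorem gives $m_*\to m_\alpha(E)$ with
\[
m_*=\bar m(\tau_0,z_0),\qquad z_0=E_N+\tau_0m_* .
\]
Lemma \ref{lem:order} also gives $v(\tau_0,z_0)\gtrsim1$. The first two bounds in \eqref{eq:initial} follow from Lemmas \ref{lem:tail} and \ref{lem:conc}.

Apply Lemma \ref{lem:conc} on a fine net of the circle $|z-z_0|=\frac12\im z_0$. W.h.p.\ $m_a=m_\alpha(E)+o(1)$ on that circle. Cauchy's estimate then gives $\sum_bq_{ab}=\tau_0m_a'(z_0)=o(1)$. So the symmetric matrix $\frac12(Q+\re q)$ has nonnegative entries and row sums $\frac12+o(1)$. By \eqref{eq:forms},
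\[
\re q\le\tfrac12(Q+\re q)\le\tfrac23 .
\]

Finally, let $f$ be a real function on the blocks. We have
\[
[H_{\tau_0},f]=(H_{\tau_0}-z_0)[f,G](H_{\tau_0}-z_0).
\]
Multiply on both sides by $\mathbf1_{\Lambda_0}$, and note that $H_{\tau_0}\mathbf1_{\Lambda_0}=H^<\mathbf1_{\Lambda_0}$. Lemma \ref{lem:large} gives
\[
cM\ip f{\Delta f}\le\|\mathbf1_{\Lambda_0}[H_{\tau_0},f]\mathbf1_{\Lambda_0}\|_\HS^2\lesssim(\log N)^8\|[f,G]\|_\HS^2 .
\]
By \eqref{eq:forms}, $\sL\ge c\tau_0(\log N)^{-8}\Delta\ge\tau_0^2\Delta$.
\end{proof}

\appendix

\section{Proofs of some estimates on the tree}

The first lemma is close to results in \cite{BDG,BCC}. We include a proof that covers all real energies.

\begin{lemma}\label{lem:tree}
On bounded subsets of $\C_+$ we have $\E|R|^{\alpha/2}\asymp1$ and $\E|R|^{3/4}\lesssim1$. The function $m_\alpha$ extends continuously to $\R$.
\end{lemma}

\begin{proof}
Let $\beta=\alpha/2$ and $y=\E(-\ii R)^\beta$. By \eqref{eq:rde} and the Laplace functional of a Poisson process,
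\begin{equation}\label{eq:mom}
\E(-\ii R)^r=\frac1{\Gamma(r)}\int_0^\infty u^{r-1}\exp\big(\ii uz-\Gamma(1-\beta)u^\beta y\big)\,\dd u,\qquad0<r\le1 .
\end{equation}
For $r<1$ we have $\re(-\ii R)^r\asymp|R|^r$. Taking $r=\beta$ gives $|y|\lesssim1/\re y$, and so $\E|R|^\beta\lesssim1$.

Suppose that $\E|R|^\beta\to0$ along a bounded sequence of $z$. Then $R\to0$ in probability, and
\[
\sum_k\xi_k|R_k|\overset d=(\E|R|^\beta)^{1/\beta}\sum_k\xi_k\to0
\]
in probability as well. This contradicts \eqref{eq:rde}. Hence $y$ stays in a compact subset of $\{\re y>0\}$, and \eqref{eq:mom} with $r=3/4$ gives the moment bound.

As $z\to E\in\R$, each limit point of $y$ is a fixed point of the right side of \eqref{eq:mom} with $r=\beta$ and $z=E$. That function is analytic in $y$ and tends to $0$ as $y\to+\infty$, so its fixed points are isolated. The set of limit points is connected, so $y$ converges. Taking $r=1$ proves the last claim.
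\end{proof}

\begin{lemma}\label{lem:global}
For fixed $z\in\C_+$ and Lipschitz $F$, the resolvent of $H$ satisfies $N^{-1}\sum_x\E F(G_{xx}(z))\to\E F(R(z))$.
\end{lemma}

\begin{proof}
For $S_{xy}\equiv1/N$ this is the result of \cite{BCC}. We show that the limit does not depend on $S$. Represent each entry as the sum of its jumps, and keep only those with modulus in $[\kappa,1/\kappa]$. Use the Hilbert--Schmidt bound for the small jumps and the rank bound for the large ones. They show that this truncation changes the diagonal of the resolvent by $O(\kappa^{1-\alpha/2}+\kappa^\alpha)$ in expected normalized $\ell^1$-norm.

Next delete the edges at sites of degree greater than $D$. By the rank bound, the error tends to $0$ as $D\to\infty$, uniformly in $N$ and $S$. The remaining matrix has bounded norm. By polynomial approximation, $G_{xx}$ is then uniformly close to a function of a graph ball of fixed radius around $x$. Since $S$ is stochastic and $\max S_{xy}\to0$, the law of this ball converges, uniformly in $x$, to a law that does not depend on $S$. It is obtained by the same deletion from a Poisson Galton--Watson tree with i.i.d.\ weights.
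\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:phase}]
Since $\im R(\ii\eta)=|R(\ii\eta)|$, the two moment bounds in Lemma \ref{lem:tree} show that $0\in\cD$.

Suppose that $E_j\to E\in\cD$ with $E_j\notin\cD$. Then there are $z_j\to E$ in $\C_+$ with $\E\varphi(R(z_j))\to0$. Take the model with $S_{xy}\equiv1/N$, and let $j=j(N)\to\infty$ slowly. Then $\im z_j\ge\tau_0$, and Lemma \ref{lem:global} gives $v(\tau_*,z_j)\to0$. This contradicts Lemma \ref{lem:order}, so $\cD$ is open.

Finally, let $\alpha=1$ and suppose that $E\notin\cD$. Along a sequence $z=E+\ii\eta\to E$, the variable $R$ converges in law to a real variable $R_0$. By Lemma \ref{lem:tree}, $|R|^{1/2}$ is uniformly integrable and $\E|R_0|^{1/2}>0$. Split the Poisson process in \eqref{eq:rde} into two independent halves, so that $\sum_k\xi_kR_k=\Sigma'+\Sigma''$.

By uniform integrability, $\Sigma'$ and $\Sigma''$ converge in law to independent, nondegenerate, real $\frac12$-stable variables $\Sigma_0'$ and $\Sigma_0''$. Their jumps have the signs taken by $R_0$, and
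\[
R_0\overset d=-(E+\Sigma'_0+\Sigma_0'')^{-1}.
\]
If $R_0\ge0$ almost surely, then $\Sigma_0'+\Sigma_0''$ is unbounded above, and this equation gives $\P(R_0<0)>0$. The case $R_0\le0$ is excluded in the same way. So $R_0$ takes both signs, and $\Sigma_0''$ has a continuous, everywhere positive density.

Let $b=\E(\im R)^{1/2}>0$. Then $\im\Sigma'\overset d=b^2Z$ for a fixed positive $\frac12$-stable variable $Z$. For large $C$, the event $\mathcal A=\{\im\Sigma'\ge b^2,\ |\Sigma'|\le C\}$ has probability bounded below, and it is independent of $\Sigma''$. By \eqref{eq:rde}, $\im R\ge b^2|R|^2$ on $\mathcal A$. Therefore
\[
b\ge b\,\E\frac{\mathbf1_{\mathcal A}}{|z+\Sigma'+\Sigma''|}.
\]
Pass to a subsequence along which $(\mathbf1_{\mathcal A},\Sigma')$ converges in law. We have $\E|u+\Sigma_0''|^{-1}=\infty$ for every real $u$. By Fatou's lemma, the expectation above tends to infinity. This is a contradiction, so $\cD=\R$.
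\end{proof}

\end{document}
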